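# Ihara's lemma for Siegel threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\bar\rho$ be a four-dimensional symplectic mod $l$ Galois representation with large image, occurring at minimal paramodular level and in Fontaine–Laffaille weight in the cohomology of a Siegel threefold. Under a local hypothesis that is empty for squarefree conductor, we prove Ihara's lemma at every prime $p\ne l$ where $\bar\rho$ is unramified. No condition is placed on $p \bmod l$ or on $\bar\rho(\mathrm{Frob}_p)$. We also show that the patched module at Iwahori level, and not only its cycle, is determined by local data.

## 1. Introduction

Ihara's lemma [Iha] says that the two degeneracy maps between modular curves are jointly injective on non-Eisenstein mod $l$ cohomology. Clozel, Harris and Taylor [CHT] conjectured a version in higher rank, and Taylor [Tay] found a way to prove automorphy lifting theorems without it. Shotton's Breuil–Mézard theorem for $l\neq p$ [Sho] explains Taylor's method by computing the cycles of patched modules in local terms. Ihara's lemma is a statement about the modules themselves. In this article we determine these modules at Iwahori level, and prove Ihara's lemma, for $GSp_4/\mathbb Q$.

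We first fix notation. Let $a\ge b\ge0$ have the same parity, and let $l>2(a+b+4)$ be prime. Let $E/\mathbb Q_l$ be a sufficiently large finite extension, with integers $\mathcal O$, uniformiser $\lambda$ and residue field $\mathbb F$. All levels $K\subset GSp_4(\mathbb A_f)$ will contain the central $\hat{\mathbb Z}^\times$. Let $\mathcal V$ be the self-dual $\mathcal O$-local system of highest weight $(a,b)$ and trivial central character on the Siegel threefold $\mathrm{Sh}_K$.

Let $\bar\rho:G_{\mathbb Q}\to GSp_4(\mathbb F)$ have multiplier $\epsilon^{-3}$, where $\epsilon$ is the cyclotomic character. Let $N_0$ be its prime-to-$l$ conductor and $\mathfrak m$ the corresponding maximal ideal of the spherical Hecke algebra. Put
$$H(K,\Lambda)=H^3(\mathrm{Sh}_{K,\bar{\mathbb Q}},\mathcal V\otimes\Lambda)_{\mathfrak m}.$$
We assume throughout:

- **(H1)** $\bar\rho(G_{\mathbb Q(\zeta_l)})=Sp_4(\mathbb F')$ for a subfield $\mathbb F'\subset\mathbb F$;
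- **(H2)** $H(K(N_0),\mathbb F)\ne0$, where $K(N_0)$ is the paramodular group;
- **(H3)** $H^0(\mathbb Q_r,\mathfrak{sp}_4(1))=0$ for each prime $r$ with $r^2\mid N_0$.

For a prime $p$, let $I_p$ be the Iwahori subgroup, $\mathcal H_p$ its Hecke algebra, $\Theta_p$ the Bernstein subalgebra and $Z_p$ the centre. Then $Z_p$ is the spherical Hecke algebra and $\Theta_p$ is free of rank eight over it. A basis gives the eight degeneracy maps.

**Theorem A.** *Let $S$ be a finite set of primes not dividing $N_0l$, and let $p\in S$. Obtain $K$ from $K(N_0)$ by choosing arbitrary parahoric levels at the primes of $S\setminus\{p\}$. Then*
$$H(K,\mathbb F)^{\oplus 8}\cong\Theta_p\otimes_{Z_p}H(K,\mathbb F)\longrightarrow H(K^pI_p,\mathbb F)$$
*is injective.*

**Corollary.** *Every non-zero $Z_p$-eigenvector in $H(K,\mathbb F)$ generates an eight-dimensional $\mathcal H_p$-module.*

For a prime $q\ne l$, let $X_q$ be the space of unipotently ramified parameters. In section 3.3 we define, by local means, a coherent sheaf $\mathcal M_q$ on $X_q$. Let $M_S$ be the patched module at Iwahori level at $S$, with the four-dimensional Galois representation divided out, and let $R_S$ be the patched ring.

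**Theorem B.** *The $R_S$-module $M_S$ is isomorphic to the pullback of $\boxtimes_{q\in S}\mathcal M_q$.*

Taking cycles gives the analogue, for $GSp_4$ at Iwahori level, of the formula for patched cycles in [Sho]. On a dense open set $\mathcal M_q$ is the coherent Springer sheaf of [BCHN], [Hel] and [Zhu]. That patched modules should be local in this way is predicted by those works and by [EH].

For Shimura curves, Ihara's lemma is due to Diamond–Taylor [DT] and Manning–Shotton [MS]. For unitary groups there are results of Boyer [Boy] and of Yang [Yan]. Yang assumes that $l$ is banal, that Frobenius is regular semisimple, and that the local field is not $\mathbb Q_p$. The last condition supplies two real places at which to change the signature, and these are not available over $\mathbb Q$. For $GSp_4$, Sorensen [Sor] proved a combinatorial variant on definite inner forms, and van Hoften [vH] used paramodular geometry to lower the level. We know of no earlier proof of Theorem A.

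The proof has a geometric half and an algebraic half. The geometric half shows that, on the kernel of the degeneracy maps, Frobenius satisfies a relation that a cyclic matrix cannot satisfy. This gives Ihara's lemma at those characteristic zero points of the patched ring where Frobenius is cyclic. Playing the action of Frobenius against the irreducibility of $\bar\rho$ is in the spirit of Mazur's principle.

The algebraic half extends the result to all points. Following Manning [Man], we exploit the self-duality of the patched module. Manning combines it with the class group of a normal deformation ring, whereas our rings have many components. We use self-duality to produce a $\mu_2$-torsor, and trivialise the torsor by scaling the monodromy operator to zero.

We use Arthur's multiplicity formula for $GSp_4$ in the form proved in [GT], and inherit its dependence on Arthur's classification.

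Section 2 describes the deformation rings, and section 3 the Hecke algebras. Section 4 proves both theorems from a list of formal properties of the patched modules. Section 5 constructs these modules, and section 6 verifies the one property that needs the geometry of special fibres.

## 2. Deformation rings

### 2.1. Definitions

Let $\hat G=Sp_4$ over $\mathcal O$, with Lie algebra $\mathfrak g$, torus $\hat T$ and Weyl group $W$. Write $\mathcal O[\hat T]=\mathcal O[y_1^{\pm1},y_2^{\pm1}]$, with simple roots $y_1/y_2$ and $y_2^2$. Call $\Phi\in\hat G$ **cyclic** if its minimal polynomial has degree four. This is the same as being regular, so it fails only in codimension three.

Fix a prime $q\ne l$ and a square root of $q$ in $\mathcal O$. Put
$$W(q)=(1+q)^2(1+q^2),\qquad c(y)=\prod_{\alpha>0}\frac{\alpha(y)-q}{\alpha(y)-1}.$$
Let $X^\natural\subset\hat G\times\mathfrak g$ be defined by $\mathrm{Ad}(\Phi)N=qN$, and let $X=X_q$ be the closure of its generic fibre. Let $X^\circ\subset X^\natural$ be the open set where $\Phi$ is cyclic or $N$ is regular.

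Suppose that $\bar\rho$ is unramified at $q$, and let $F$ be a lift of geometric Frobenius. To a lift $\rho$ with unipotent inertia we attach $\Phi=q^{3/2}\rho(F)^{-1}$ and its monodromy operator $N$. This identifies the reduced, $\mathcal O$-flat unipotent lifting ring with the completed local ring of $X$ at $(\bar\Phi,0)$.

Let $\tilde X$ classify points of $X^\natural$ together with a Borel subgroup $B\ni\Phi$ such that $N$ lies in the nilradical $\mathfrak n$ of $\mathfrak b$. Define $y:\tilde X\to\hat T$ by the image of $\Phi$, normalised so that its eigenvalues on $\mathfrak g/\mathfrak b$ are the $\alpha(y)$ for $\alpha>0$.

### 2.2. Geometry of $X$

Fixing the orbit of $N$ gives a stratum of $X^\natural$ that is smooth over $\mathcal O$ of relative dimension $10$, since $\Phi$ then runs over a torsor for the centraliser of $N$. The connected components of the strata are as follows. Here $\varepsilon=\pm1$, the $t$'s are variables, and $d$ is the number of Borel subgroups above a geometric generic point.

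| type | rank $N$ | eigenvalues of $\Phi$ | eigenvalues on $\mathfrak g/[\mathfrak g,N]$ | $d$ |
|---|---|---|---|---|
| I | 0 | $t_1^{\pm1},\ t_2^{\pm1}$ | $1,\ 1,$ all $\alpha(\Phi)$ | 8 |
| II | 1 | $\varepsilon q^{\pm1/2},\ t^{\pm1}$ | $1,\ t^{\pm2},\ q^{-1},\ \varepsilon q^{-1/2}t^{\pm1}$ | 4 |
| III | 2 | $t^{\pm1}q^{\pm1/2}$ | $1,\ q^{-1},\ q^{-1}t^{\pm2}$ | 4 |
| IV | 3 | $\varepsilon q^{\pm1/2},\ \varepsilon q^{\pm3/2}$ | $q^{-1},\ q^{-3}$ | 1 |
| V | 2 | $\pm q^{\pm1/2}$ | $-1,\ q^{-1},\ q^{-1},\ -q^{-1}$ | 2 |

Thus $X_E$ is a complete intersection. It is smooth exactly where $q$ does not appear in the fourth column, and so it is reduced. Let $\Omega$ be the residue form that generates its dualising sheaf. At a generic point $\Phi$ has distinct eigenvalues, and the points of $\tilde X$ above it are the $y$ with $c(y)\ne0$.

**Lemma 2.1.** *At a singular point of $X_E$ of codimension one, $\Phi$ is cyclic. Hence a codimension one point of $X_E$ outside $X^\circ$ is a regular point of a component with $d\le4$.*

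*Proof.* Such a point is the generic point of a divisor in a stratum. By the table, $\Phi$ has distinct eigenvalues there, except in type II with $t=\varepsilon q^{\pm1/2}$. That divisor is irreducible. On it the semisimple part of $\Phi$ has centraliser $GL_2$, and one root subgroup of this $GL_2$ centralises $N$. Multiplying the semisimple part by a non-trivial element of that subgroup gives a cyclic point of the divisor. ∎

**Lemma 2.2.** *Over $X^\circ$, the map $\tilde X\to X^\natural\times\hat T$ is a closed immersion, and $\tilde X$ is a reduced, $\mathcal O$-flat local complete intersection. Its dualising sheaf is generated by $\tilde\Omega=(q-1)^2c(y)\,\Omega$.*

*Proof.* A regular $N$ determines the flag. So does the pair $(\Phi,y)$ when $\Phi$ is cyclic, because a locally free quotient of a cyclic module is determined by its characteristic polynomial. The map is therefore a proper monomorphism. It follows that both fibres of $\tilde X|_{X^\circ}$ over $\mathcal O$ have dimension at most $10$.

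Let $\tilde G\to\hat G$ be the Grothendieck–Springer map. Then $\tilde X$ is the zero locus of the section $(\mathrm{Ad}\,\Phi-q)N$ of $\mathfrak n$ on the total space of $\mathfrak n$ over $\tilde G$, which is smooth of relative dimension $14$. So $\tilde X|_{X^\circ}$ is a flat local complete intersection. It is generically étale over $X_E$, hence reduced.

By adjunction its dualising sheaf is pulled back from that of $\tilde G$, which has an invariant generator. Up to a unit, the Jacobian of $\tilde G\to\hat G$ is $\det(\mathrm{Ad}\,\Phi-1\mid\mathfrak g/\mathfrak b)$. Eliminating the coordinates of $N$ in $\mathfrak g/\mathfrak n$ contributes $\det(\mathrm{Ad}\,\Phi-q\mid\mathfrak g/\mathfrak n)$. The ratio of the second determinant to the first is $(q-1)^2c(y)$. ∎

Since $N^4=0$ on $X$, each generic point $\xi$ of $X_{\mathbb F}$ is the generic point of the special fibre of a stratum. Call $\xi$ **special** if it has type V and $q\equiv-1\bmod l$.

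**Lemma 2.3.** *Every such $\xi$ lies in $X^\circ$. If $\xi$ is not special, then $\tilde X$ is smooth over $\mathcal O$ above $\xi$. If $\xi$ is special, then:*

1. *$\Phi$ is cyclic at $\xi$, and the components of $X$ through $\xi$ have type IV or V;*
2. *every point of $\tilde X$ above $\xi$ lies on a component above the one of type V;*
3. *the component of type V is smooth at $\xi$, and $(q+1)W(q)(q-1)^2\Omega$ generates its dualising sheaf there.*

*Proof.* Suppose that $\xi$ is not special. According to its type, let $L$ be $\hat T$, $SL_2\times\mathbb G_m$, $GL_2$, $\hat G$ or $SL_2\times SL_2$, so that $\Phi\in L$ and $N$ is regular in $\mathfrak l$. Then $L$ is the stabiliser of a decomposition of the standard representation into sums of generalised eigenspaces of $\Phi$. Outside type IV, $\Phi$ is generically cyclic on each summand; if $q\equiv1$, multiply by $\exp N$ to see this. So $\xi\in X^\circ$.

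Any $B$ above $\xi$ meets $L$ in a Borel subgroup, and $[\mathfrak b\cap\mathfrak l,N]=\mathfrak n\cap\mathfrak l$. The eigenvalues of $\Phi$ on $\mathfrak n/(\mathfrak n\cap\mathfrak l)$ are non-constant in types I–III, and are $-1,-q$ in type V. None equals $q$. Thus $[\mathfrak b,N]+(\mathrm{Ad}\,\Phi-q)\mathfrak n=\mathfrak n$, which is the Jacobian criterion.

Now let $\xi$ be special. The root subgroup with eigenvalue $-q=1$ centralises $N$, and gives a cyclic point as in Lemma 2.1. The rank two stratum is smooth over $\mathcal O$, so the component of type III does not contain $\xi$. This proves (1).

Above type IV we have $y=\varepsilon(q^{-3/2},q^{-1/2})$. This is congruent to the value $\varepsilon(-q^{-1/2},q^{-1/2})$ above type V, so (2) follows from Lemma 2.2.

On any stratum, $\det(\mathrm{Ad}\,\Phi-q\mid\mathfrak g/[\mathfrak g,N])\,\Omega$ generates the dualising sheaf. The table now gives (3). ∎

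### 2.3. Contraction

A **complete graded ring** is the completion $R=\prod_{i\ge0}R_i$ of a finitely generated graded algebra over a complete noetherian local $\mathcal O$-algebra $R_0$ of residue characteristic $l$. Let
$$r:\operatorname{Spec}R\to\operatorname{Spec}R_0\subset\operatorname{Spec}R$$
be the retraction, and let $\delta$ be the derivation acting by $i$ on $R_i$. In our examples $N$ has degree one and $\Phi$ has degree zero.

**Lemma 2.4.** *Let $R$ be a complete graded ring. In (2) and (3), assume that its residue field is finite, and let $V\subset\operatorname{Spec}R_0[1/l]$ be open.*

1. *A prime $\mathfrak p$ minimal over a homogeneous ideal specialises to $r(\mathfrak p)$. In particular, if $R$ is $\mathcal O$-flat and $R_0$ is a domain, then $\operatorname{Spec}R[1/l]$ is connected.*
2. *If a $\delta$-stable ideal of $R[1/l]$ has no zero on $V$, then it has none on $r^{-1}(V)$.*
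3. *A $\mu_2$-torsor on $r^{-1}(V)$ that is trivial on $V$ is trivial.*

*Proof.* (1) Before completion, primes minimal over a homogeneous ideal are homogeneous, and the completion of a graded domain is a domain. So $\mathfrak p\subset(\mathfrak p\cap R_0)+R_{>0}$.

(2) As $R[1/l]$ is Jacobson, it suffices to show that if $x:R\to\mathcal O_{E'}$ is a zero of the ideal, with $E'/E$ finite, then so is $r(x)$. Let $f=\sum f_i$ lie in the ideal. The series $\sum t^if_i(x)$ converges on the closed unit disc. It vanishes at $t=1$, as do its images under all powers of $t\,d/dt$. It is therefore zero, and $f_0(x)=0$.

(3) Let $R\langle t\rangle$ be the $\mathfrak m_R$-adic completion of $R[t]$. Put $U=r^{-1}(V)$, let $j:U\to\operatorname{Spec}R$ be the inclusion, and let $U_t$ be the preimage of $U$ in $\operatorname{Spec}R\langle t\rangle$.

The map $R\to R\langle t\rangle$ is regular. By Popescu's theorem and smooth base change, $Rj_*\mu_2$ is compatible with it. By Gabber's affine analogue of proper base change [Gab], $R\Gamma(U_t,\mu_2)$ is therefore the cohomology of the affine line over the residue field, with coefficients pulled back from the closed point. Hence $H^1(U,\mu_2)\cong H^1(U_t,\mu_2)$.

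The homomorphism $\sum f_i\mapsto\sum t^if_i$ gives a second map $U_t\to U$. By the last paragraph, the pullback of a torsor along it has isomorphic restrictions to $t=1$ and $t=0$. These are the torsor itself and the pullback by $r$ of its restriction to $V$. ∎

## 3. Hecke algebras

### 3.1. The Bernstein presentation

See [HKP] for the standard facts used here. The Iwahori–Hecke algebra $\mathcal H=\mathcal H_q$ of $PGSp_4(\mathbb Q_q)$ over $\mathcal O$ has generators $T_0,T_1,T_2,u$. They satisfy the braid relations of type $\tilde C_2$ and
$$(T_i-q)(T_i+1)=0,\qquad u^2=1,\qquad uT_iu=T_{2-i}.$$
The hyperspecial, paramodular, Klingen and Siegel parahorics correspond to $\{1,2\}$, $\{0,2\}$, $\{2\}$ and $\{1\}$. Let $\mathcal H_W$ be generated by $T_1,T_2$, and let $e\in\mathcal H_W[1/l]$ be the idempotent of the sign character.

We have $\Theta=\mathcal O[\hat T]$ and $Z=\Theta^W=\mathcal O[\hat G]^{\hat G}$. Here $s_1$ inverts $y_2$, and $s_2$ exchanges $y_1$ and $y_2$. The element $U_q=q^{3/2}y_1$ is the product of $u$ and $T_2T_1T_2$ given by summing over complementary Lagrangian subgroups. For $\theta\in\Theta$ and a simple reflection $s=s_\alpha$ of $W$,
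$$T_s\theta-\theta^sT_s=(q-1)\frac{\theta-\theta^s}{1-\alpha^{-1}},\qquad e\theta e=W(q)^{-1}\sum_{w\in W}w(\theta c)\,e.\tag{3.1}$$

Let $\theta_\rho=y_1^2y_2$, let $\mathrm{Alt}$ denote antisymmetrisation under $W$, and put $\partial(\theta)=\mathrm{Alt}(\theta)/\mathrm{Alt}(\theta_\rho)$. Since $\hat G$ is simply connected, $\partial$ freely generates $\operatorname{Hom}_Z(\Theta,Z)$ over $\Theta$.

Suppose that $M$ is an $\mathcal H$-module and that $\mathrm{tr}:M\to M'$ is $Z$-linear with $\mathrm{tr}\circ T_s=q\,\mathrm{tr}$ for $s=1,2$. Define
$$\beta:M\to\operatorname{Hom}_Z(\Theta,M'),\quad\beta(m)(\theta)=\mathrm{tr}(\theta m),\qquad\mathrm{wh}(m)=\mathrm{tr}(\theta_\rho m).$$
Identifying $\Theta$ with $\mathrm{triv}\otimes_{\mathcal H_W}\mathcal H$ makes $\beta$ a map of $\mathcal H$-modules. From (3.1) we get $T_s\partial=-\partial$.

After inverting $l$, a functional in the image of $e$ kills $\Theta^{s_1}$ and $\Theta^{s_2}$, since $\Theta^s$ commutes with $T_s$. It is therefore antisymmetric. Thus
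$$\beta(n)=\partial\otimes\mathrm{wh}(n)\qquad\text{for }n\in eM[1/l].\tag{3.2}$$

### 3.2. The universal spherical module

Let $\Phi\in\hat G(\bar E)$ define the character $\chi$ of $Z$. Put $\mathbb M_\chi=\chi\otimes_Z\mathcal H\otimes_{\mathcal H_W}\mathrm{triv}$. This module has dimension eight and the same constituents as the principal series. Its dual is generated by $\partial$, so every non-zero submodule contains the sign character. Its socle is therefore simple.

We use the names of [RS] for the constituents, and the following facts from Table A.15 there.

- The constituents containing the sign character are I, IIa, IIIa, IVa, Va and VIa. Of these, only IVa and Va have no Siegel-fixed vector.
- In groups IV and V, the constituents b, c and d all have Siegel-fixed vectors, and d is the spherical one.
- IVc, Vb and Vc each have a one-dimensional space of paramodular vectors.
- Va, Vb and Vc have dimension two, with one-dimensional spaces of Klingen-fixed vectors. Va has no paramodular vector.

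**Lemma 3.1.** *Let $\Phi$ be cyclic and let $Q$ be a quotient of $\mathbb M_\chi$ with generator $h$. Suppose that for all polynomials $f$:*

1. *if $f(y_1)h=0$, then $f(\Phi)=0$;*
2. *if $0\ne v\in Q$ satisfies $T_0v=T_2v=qv$, $uv=\varepsilon v$ and $f(y_1)v=0$, then each eigenvalue of $\Phi$ is a root of $f$, or $-\varepsilon q^{-1/2}$, or $q^{1/2}$ times a root of unity.*

*Then $Q=\mathbb M_\chi$.*

*Proof.* By (1), the Siegel-fixed vectors $y_1^ih$ for $0\le i\le3$ are independent. So the kernel of $\mathbb M_\chi\to Q$ has no Siegel-fixed vector. If the kernel is non-zero, it must therefore be IVa or Va.

Suppose it is IVa. Up to a common sign, the eight weights of $\Theta$ are distributed as follows:

- IVa has $(q^{-3/2},q^{-1/2})$, and IVd has $(q^{3/2},q^{1/2})$;
- IVc has the three remaining weights with a coordinate $q^{-1/2}$;
- IVb has the three remaining weights with a coordinate $q^{1/2}$.

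No simple reflection takes a weight of IVc to one of IVb. By (3.1), the maximal submodule of $Q$ is then IVb $\oplus$ IVc. On IVc the eigenvalues of $y_1$ are $q^{-1/2}$ and $q^{3/2}$. The eigenvalue $q^{-3/2}$ of $\Phi$ contradicts (2).

Suppose the kernel is Va. Then Vb or Vc is a submodule of $Q$. On it the commuting operators $T_0,T_2$ have the same $q$-eigenline, so they are equal and $u$ is a scalar $\varepsilon$. The submodule is thus the reflection representation of $\mathcal H_W$, on which $(T_1T_2)^2=-q^2$. So $y_1=-\varepsilon q^{1/2}T_1^{-1}$ has eigenvalues $-\varepsilon q^{-1/2}$ and $\varepsilon q^{1/2}$. The eigenvalue $\varepsilon q^{-1/2}$ of $\Phi$ contradicts (2). ∎

### 3.3. The sheaf $\mathcal M_q$

Let $\tilde{\mathcal K}$ be the ring of rational functions on $\tilde X|_{X^\circ}$. Let $\mathcal L_q\subset\tilde{\mathcal K}$ be the image of $\mathcal O_X\otimes\Theta$. Give $\tilde{\mathcal K}$ the pairing $(\phi,\psi)\mapsto\mathrm{Tr}(\phi\psi\tilde\Omega)$, and form dual lattices with respect to the dualising sheaf of $X$. By Lemma 2.2, $\mathcal L_q$ is self-dual over $X^\circ$.

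Let $z$ be a codimension one point of $X$. If $z\in X^\circ$, put $\mathcal M_z=\mathcal L_{q,z}$. Otherwise, by Lemmas 2.1 and 2.3, $z$ is a regular point of $X_E$. Choose a uniformiser $\varpi$ and put
$$\mathcal M_z=\sum_{i\in\mathbb Z}\left(\varpi^i\mathcal L_{q,z}\cap\varpi^{-i}\mathcal L_{q,z}^\vee\right).\tag{3.3}$$

**Definition 3.2.** $\mathcal M_q$ is the sheaf of elements of $\tilde{\mathcal K}$ that lie in $\mathcal M_z$ at every codimension one point $z$.

It is coherent and $\mathcal O$-flat, and satisfies Serre's condition $S_2$.

## 4. Ihara's lemma

### 4.1. Formal properties of the patched modules

Fix $S$. For $J\subset S$, let $R_J$ be the completed local ring of
$$\prod_{q\in J}X_q\times\prod_{q\in S\setminus J}\hat G\times\mathbb A^g$$
at the point given by $\bar\rho$ and the origin; the integer $g$ comes from patching. This ring is reduced and equidimensional. Its degree zero part $A=R_\emptyset$ is regular.

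In sections 5 and 6 we construct modules $M_J$ with the following properties.

**(P1)** $M_J$ is a maximal Cohen–Macaulay $R_J$-module with a commuting action of $\mathcal H_J=\bigotimes_{q\in J}\mathcal H_q$, whose centre acts through $R_J$. Also $M_\emptyset\ne0$.

**(P2)** There is a perfect $R_J$-bilinear pairing $\langle\ ,\ \rangle:M_J\times M_J\to\omega_{R_J}$ into the canonical module. The operators $T_1$, $T_2$ and those of $\Theta_q$ are self-adjoint for each $q\in J$.

**(P3)** Let $e$ be the product of the sign idempotents. On a component in the support of $M_J$, the module $eM_J[1/l]$ has rank one, and the rank of $M_J$ is the product of the numbers $d$.

**(P4)** For $q\in J$ there are $R_J\otimes\mathcal H_{J\setminus q}$-linear surjections $\mathrm{tr}_q:M_J\to M_{J\setminus q}$. They commute with each other and satisfy $\mathrm{tr}_q\circ T_s=q\,\mathrm{tr}_q$ for $s=1,2$. The resulting map
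$$\beta_q:M_J\to\operatorname{Hom}_{Z_q}(\Theta_q,M_{J\setminus q})$$
is surjective at every characteristic zero point where $\Phi_q$ is cyclic.

**(P5)** For $J'\subset J$, put $T^\flat=\prod_{q\in J'}(T_{0,q}+1)$, and let $t_{J'}:M_J\to M^\flat=M_J/\ker T^\flat$ be the quotient map. Then:

- $M^\flat$ is maximal Cohen–Macaulay and has a pairing as in (P2) for the primes of $J\setminus J'$;
- $\langle t_{J'}n,t_{J'}n\rangle=\langle n,T^\flat n\rangle$ for $n\in eM_J[1/l]$;
- if $M^-$ is the common kernel of the $T_{2,q}+1$ for $q\in J'$, then $M^\flat/t_{J'}(M^-)$ is $\lambda$-torsion free.

Property (P5) is needed only for primes congruent to $-1$ modulo $l$.

**Theorem 4.1.** *Assume (P1)–(P5). Then $M_J$ is the pullback of $\boxtimes_{q\in J}\mathcal M_q$, and every $\beta_q$ is surjective.*

### 4.2. The pairing

Fix $J$, and drop it from the notation. Let $\mathcal K$ be the total ring of fractions of $R$, and let $\tilde R$ be the pullback of $\boxtimes\mathcal L_q$. The symbols $c$, $\partial$, $\tilde\Omega$, $X$, $\tilde X$ and $X^\circ$ now denote products over $J$. The map $\operatorname{Spec}R\to X$ is regular, so the results of section 2.2 transfer to $R$.

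Put $M^e=eM[1/l]$, and define a perfect form $b:M^e\times M^e\to R[1/l]$ by
$$\langle n,n'\rangle=b(n,n')\prod_{q\in J}W(q)(q-1)^2\Omega_q.$$

At a generic point of the support of $M$, let $n$ generate $M^e$. By (3.1),
$$\langle\theta n,\theta'n\rangle=b(n,n)\,\mathrm{Tr}(\theta\theta'\tilde\Omega).$$
The rank of this form is the number of $y$ with $c(y)\ne0$. By (P3), that is the rank of $M$. So $n$ freely generates $M$ over $\tilde R$ at that point. As $M$ is torsion free, it is an $\tilde R$-module.

Write $\langle m,m'\rangle=\mathrm{Tr}(\{m,m'\}\tilde\Omega)$, with $\{\ ,\ \}$ bilinear over $\tilde R$. Then
$$\{n,n\}=b(n,n)\qquad\text{for }n\in M^e\otimes\mathcal K.$$
By Lemma 2.2 and duality for finite morphisms, **the form $\{\ ,\ \}$ is perfect and $\tilde R$-valued over $X^\circ$.**

The module $M_\emptyset$ is free of rank one over $A$; fix a basis. Let $\beta:M\to\operatorname{Hom}_Z(\Theta,A)$ and $\mathrm{wh}:M^e\to A[1/l]$ be the composites over all $q\in J$. Let $V\subset\operatorname{Spec}A[1/l]$ be the open set where all $\Phi_q$ are cyclic. By (P4) and (3.2), both $\beta$ and $\mathrm{wh}$ are surjective on $V$. So there is $\kappa\in\operatorname{Frac}(A)^\times$ with
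$$b(n,n')\equiv\kappa\,\mathrm{wh}(n)\,\mathrm{wh}(n')\bmod R_{>0}.$$

**Lemma 4.2.** *$\kappa$ is a unit of $A$.*

*Proof.* Let $\mathfrak p$ be a height one prime of $A$. All $\Phi_q$ are cyclic at $\mathfrak p$, so $\beta$ is surjective there if $\mathfrak p\ne(\lambda)$. If $\mathfrak p=(\lambda)$, no root takes the value $1$ or $q$, and the target of $\beta$ is a simple $\mathcal H$-module modulo $\mathfrak p$. The map $\beta$ is non-zero modulo $\mathfrak p$ because the traces are surjective, so it is surjective in this case too.

For each $q$, at most one root takes the value $q$ at $\mathfrak p$. We may therefore choose a point $\tilde{\mathfrak p}$ of $\operatorname{Spec}\tilde R$ above $\mathfrak p$ at which each $\mathrm{Ad}\,\Phi_q-q$ is invertible on $\mathfrak n$. Near $\tilde{\mathfrak p}$ we have $N=0$, so $\beta$ is an isomorphism there. The generator $m=\beta^{-1}(\partial)$ satisfies $\{m,m\}=\kappa$. Since the form is perfect, $\kappa$ is a unit at $\mathfrak p$. ∎

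We rescale the pairings so that $\kappa=1$.

### 4.3. The distinguished vector

**Proposition 4.3.** *There is $n\in M^e$ with $b(n,n)=1$ and $\mathrm{wh}(n)=1$.*

*Proof.* Let $\tau\subset R[1/l]$ be the ideal generated by the values of $b$. Where $\tau$ is the unit ideal, $M^e$ has a free summand of rank one. The complement is torsion free of rank zero, so $M^e$ is invertible there.

As $\mathrm{wh}$ is surjective on $V$, the ideal $\tau$ has no zero on $V$. Put $U=r^{-1}(V)$. By Lemma 2.1, $U$ contains the minimal primes and the singular height one primes of $R[1/l]$. By Lemma 2.4(1), these specialise to points of $V$, so $M^e$ is invertible at them. At the other height one primes the local ring is a discrete valuation ring. Thus $M^e$ is invertible in codimension one.

On $M^e\otimes\mathcal K$ there is a unique connection $\nabla$ along $\delta$ satisfying
$$\delta\, b(n,n')=b(\nabla n,n')+b(n,\nabla n').$$
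On a local generator it is given by $\nabla n=\frac{\delta b(n,n)}{2b(n,n)}\,n$. So it preserves $M^e$ in codimension one, and hence everywhere, as $M^e$ is $S_2$. It follows that $\tau$ is $\delta$-stable. By Lemma 2.4(2), $M^e$ is invertible on $U$.

The sections with $b(n,n)=1$ now form a $\mu_2$-torsor on $U$. It has the section $\mathrm{wh}^{-1}(1)$ on the connected scheme $V$. By Lemma 2.4(3), it has a section $n$ on $U$ with $\mathrm{wh}(n)=1$.

A height one prime of $R[1/l]$ outside $U$ is regular, and there $b(n,n)=1$ forces $n$ to be a generator. Thus $n\in M^e$. ∎

**Proposition 4.4.** *The vector $n$ lies in $M$.*

*Proof.* Since $M$ is $S_2$, it suffices to show that $n\in M_\xi$ for each prime $\xi$ minimal over $\lambda$. Let $J(\xi)$ be the set of $q$ for which the image of $\xi$ in $X_q$ is special.

We first show that
$$t_{J(\xi)}(n)\in M^\flat_\xi.\tag{4.1}$$
On a component of type IV at $q$ we have $T_0=T_2=-1$. On one of type V the Hecke module is Va, where $(T_0,T_2)$ has joint eigenvalues $(q,-1)$ and $(-1,q)$; in particular $T_0n=qn$ there.

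By Lemma 2.3, $M^\flat_\xi$ is therefore a self-dual module of rank one over a regular one-dimensional ring. This ring is pulled back from the product of the type V components for $q\in J(\xi)$ and the $\tilde X_q$ for the other $q$. By (P5) and (3.1), the pairing of $t_{J(\xi)}n$ with itself over this ring is
$$\prod_{q\in J(\xi)}(q+1)W(q)(q-1)^2\Omega_q\prod_{q\notin J(\xi)}\tilde\Omega_q.$$
This generates the dualising module, so $t_{J(\xi)}n$ generates $M^\flat_\xi$. This proves (4.1), and finishes the proof when $J(\xi)$ is empty.

In general put $J'=J(\xi)$, and grade $R$ and $\tilde R$ using only the $N_q$ with $q\in J'$. Let $x=r(\xi)$ for this grading; it lies over $X^\circ$ by Lemma 2.3. A prime $\xi'\subset x$ minimal over $\lambda$ has $J(\xi')\subset J'$, so $t_{J'}$ factors through $t_{J(\xi')}$. By (4.1) and the $S_2$ property, $t_{J'}n\in M^\flat_x$.

By (P5) there is $m\in M^-_x$ with $t_{J'}m=t_{J'}n$. On components that have type V at every $q\in J'$, the operator $T^\flat$ is injective on $M^-$. Hence $m=n$ on these components.

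Let $\tilde\xi$ be a point of $\operatorname{Spec}\tilde R$ above $\xi$, and let $B$ be the completed local ring at its specialisation $r(\tilde\xi)$. By Lemma 2.3(2), the element $\{m,m\}\in B$ equals $1$ on some component. It is therefore a unit, of the form $s^{-2}$ with $s\in B$, and $m$ generates $M\otimes_{\tilde R}B$.

Write $n=fm$ with $f\in B[1/l]$. Then $(f/s)^2=1$. The ring $B$ is complete graded and $\mathcal O$-flat, with regular degree zero part. By Lemma 2.4(1), $\operatorname{Spec}B[1/l]$ is connected, so $f=\pm s\in B$. Thus $n$ is integral at $\tilde\xi$. ∎

### 4.4. Proofs of the theorems

*Proof of Theorem 4.1.* We claim that multiplication by $n$ identifies the pullback of $\boxtimes\mathcal M_q$ with $M$. Both are $S_2$, so we compare them at a height one prime $\mathfrak p$. Over $X^\circ$, the lattices $\tilde Rn\subset M$ are both self-dual, hence equal.

Otherwise $\mathfrak p$ has characteristic zero. It lies over a point as in (3.3) for one $q$, and over generic points for the others. The factor of $M\otimes\mathcal K$ at $q$ is a quotient of the regular representation of $\mathcal H_W$. It contains the sign character and has dimension at most four, so it is multiplicity free.

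Let $\mathcal H_W$ act at $q$ and $\Theta$ at the other primes. After an unramified extension of the discrete valuation ring $R_{\mathfrak p}$, the lattice $\tilde R_{\mathfrak p}n$ is an orthogonal sum $\bigoplus L_i$ for this action. Every stable lattice has the form $\bigoplus\varpi^{a_i}L_i$. If $L_i^\vee=\varpi^{-d_i}L_i$, the only possible self-dual stable lattice is $\bigoplus\varpi^{-d_i/2}L_i$. So this is $M_{\mathfrak p}$, and it is also the lattice given by (3.3). The claim follows. Taking $J=\{q\}$ shows that $1\in\mathcal M_q$ near the point given by $\bar\rho$.

Now let $q\in J$, and write $R',M',n'$ for the objects attached to $J\setminus q$. By (3.2), $\beta_q(n)=\partial_q\otimes fn'$ for some $f\in R'[1/l]$ with $fn'\in M'$ and constant term $1$.

At primes minimal over $\lambda$ we have $M'=\tilde R'n'$, so $f$ preserves $M'$ there, and hence everywhere. The ring $R'[f]\subset R'[1/l]$ is therefore finite over $R'$. It is connected by Lemma 2.4(1), so it is local. As $f$ has constant term $1$, it is a unit, and $fM'=M'$.

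For a section $\phi$ of $\boxtimes_{q'\in J\setminus q}\mathcal M_{q'}$ we have $\phi n\in M$ and $\beta_q(\phi n)=\partial_q\otimes f\phi n'$. So the image of $\beta_q$ contains $\partial_q\otimes M'$, which generates the target over $\Theta_q$. ∎

*Proof of Theorems A and B.* Theorem B is the case $J=S$. Reduce $\beta_p:M_S\to\operatorname{Hom}_{Z_p}(\Theta_p,M_{S\setminus p})$ modulo the maximal ideal of the ring $S_\infty$ of section 5.3, and dualise. This gives Theorem A for Iwahori level at $S\setminus\{p\}$. Other parahoric levels follow, since pullback to Iwahori level is injective by Lemma 5.1 and $\Theta_p$ is free over $Z_p$. ∎

## 5. The patched modules

### 5.1. Cohomology

Our levels need not be neat. Each has a neat normal subgroup whose index involves only the primes $2,3,5$, obtained by shrinking at $2$ or at $3$ as we please. As $l\ge11$, we may pass to such a subgroup and take invariants, and we do so without comment.

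**Lemma 5.1.** *After localising at $\mathfrak m$, cohomology with coefficients in $\mathcal V$ or $\mathcal V/\lambda^j$ is concentrated in degree three and equals compactly supported cohomology. If $K'\lhd K$, then $H(K',\mathcal O)$ is projective over $\mathcal O[K/K']$, and $H(K,\Lambda)=H(K',\Lambda)^{K/K'}$.*

*Proof.* The proper Levi subgroups are products of copies of $GL_1$ and $GL_2$. So eigensystems on the Borel–Serre boundary have reducible Galois representations, and the boundary does not contribute.

By (H1) and Chebotarev, there is an odd prime $r\nmid l$ of hyperspecial level at which no root takes the value $r$ on $\bar\rho(\mathrm{Frob}_r)$. The main theorem of [YZ] says that, for a Shimura variety of abelian type and $l$ greater than the Coxeter number, mod $l$ cohomology localised at such a parameter vanishes below the middle degree. Apply this at a level where $\mathcal V/\lambda$ is constant, and descend by Hochschild–Serre. Poincaré duality gives vanishing above the middle degree.

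Finally, the cohomology at level $K'$ is computed by a perfect complex over $\mathcal O[K/K']$. Its only cohomology group is $\mathcal O$-free, hence projective. ∎

In particular, pullback maps are injective and trace maps are surjective.

### 5.2. Galois representations

Since $\bar\rho$ is irreducible, only cuspidal $\pi$ of general type contribute. By [GT] and [Wei],
$$H(K,\bar E)=\bigoplus\rho_\pi\otimes\pi_f^K,\tag{5.1}$$
where each member $\pi_f$ of a contributing global packet occurs exactly once. The representation $\rho_\pi$ is crystalline at $l$. At other primes it is pure and compatible with the local Langlands correspondence; see [Mok, Theorem 3.5] and [BCGP, §2.7].

The Hecke algebra $\mathbb T$ acting on $H(K,\mathcal O)$ is reduced and $\mathcal O$-flat, and carries a symplectic lift $\rho_{\mathbb T}$ of $\bar\rho$. The map $\mathbb T[G_{\mathbb Q}]\to M_4(\mathbb T)$ is surjective, and by (5.1) its kernel kills $H(K,\mathcal O)$. So
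$$H(K,\mathcal O)=\rho_{\mathbb T}\otimes_{\mathbb T}\Pi(K)$$
for a module $\Pi(K)$ carrying all the Hecke operators. Spherical Hecke operators for $PGSp_4$ are self-adjoint. Poincaré duality and the symplectic form on $\rho_{\mathbb T}$ therefore give a perfect pairing $(\ ,\ )$ on $\Pi(K)$ for which $\mathbb T$ is self-adjoint.

At Iwahori level, the adjoint of $T_x$ is $T_{x^{-1}}$. The longest element $w_0\in W$ inverts all translations, and $T_{w_0}$ commutes with $T_1$ and $T_2$. Hence, for the appropriate sign, the pairing
$$\langle m,m'\rangle=(m,T_{w_0}^{\pm1}m')$$
makes $T_1$, $T_2$ and $\Theta$ self-adjoint. It agrees with $(\ ,\ )$ when $m$ is a sign vector. Up to a unit, it makes $\beta_q$ adjoint to the degeneracy map. We make this modification at every prime of Iwahori level.

### 5.3. Patching

We impose the following local conditions, all with multiplier $\epsilon^{-3}$.

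- At $l$ we take the Fontaine–Laffaille condition. It is formally smooth of relative dimension $14$ [Boo, Theorem 5.2].
- At $r\,\|\,N_0$ we take unipotent lifts with $N$ in the minimal nilpotent orbit. This is the smooth stratum of type II. Every $\pi_r$ that occurs has type IIa, so the condition holds for $\rho_{\mathbb T}$.
- At $r$ with $r^2\mid N_0$ we take all lifts. By (H3) this is formally smooth of relative dimension $10$.
- At $q\in S$ we take the completion of $X_q$.

Let $\Sigma$ be the set of all these primes. By (H1) there are sets $Q$ of Taylor–Wiles primes, at which Frobenius has distinct eigenvalues. We apply the usual construction for $GSp_4$ ([GeTi]; [BCGP, §§2.4, 7.5, 7.6]) to all the modules at once, as in [Sho, §5.4].

Lemma 5.1 gives the required freeness over the ring $\mathcal O[\Delta_Q]$ of diamond operators. We obtain a power series ring $S_\infty$ and modules $M_J$, finite free over $S_\infty$, with
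$$\dim S_\infty=11\#\Sigma+2\#Q=\dim R_J.$$
The ring $S_\infty$ acts through $R_J$. Modulo its augmentation ideal $\mathfrak a$, the module $M_J$ is $\Pi(K_J)$, where $K_J\subset K(N_0)$ is Iwahori at $J$. This gives (P1), the statement on centres being local–global compatibility. The trace maps give the first part of (P4).

For (P2), modify the pairing at the primes of $Q$ by $T_{w_0}^{\pm1}$ as well, using a lift of $w_0$ to the normaliser of the torus. The diamond operators and the $U$-operators at $Q$ become self-adjoint. So the pairing is perfect on the summand that is patched, and
$$\sum_{\gamma\in\Delta_Q}\langle m,\gamma m'\rangle\gamma^{-1}$$
is a perfect $\mathcal O[\Delta_Q]$-bilinear pairing. Including it in the patching data gives an $R_J$-linear isomorphism $M_J\cong\operatorname{Hom}_{S_\infty}(M_J,S_\infty)$. By local duality the target is $\operatorname{Hom}_{R_J}(M_J,\omega_{R_J})$. This is the argument of [Man].

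For (P3), a component in the support is finite and surjective over $\operatorname{Spec}S_\infty$. It therefore contains a characteristic zero point above $\mathfrak a$, which comes from some $\rho_\pi$. By purity this is a smooth point of $\operatorname{Spec}R_J[1/l]$. So $M_J$ is free there, and we may compute ranks from (5.1).

At $r\mid N_0$, the conductor of $\rho_\pi$ is at least that of $\bar\rho$, so it equals the paramodular level. By the newform theory of [RS, §7.5], the packet has a one-dimensional space of fixed vectors. At $q\in J$, the members with Iwahori-fixed vectors are as follows, by [RS, Table A.15].

| type of component | I | II | III | IV | V |
|---|---|---|---|---|---|
| members | I | IIa | IIIa, or VIa and VIb | IVa | Va |
| total dimension | 8 | 4 | 4 | 1 | 2 |

In each case the sign character occurs once. This proves (P3).

For (P5), let $P_q$ be the paramodular group, so that $P_q/I_q=\mathbb P^1(\mathbb F_q)\times\mathbb P^1(\mathbb F_q)$. Put $C_q=\mathcal O[\mathbb P^1(\mathbb F_q)]$, and let $C_q^0$ be its degree zero part. By Lemma 5.1, patching with coefficients in a lattice $\sigma$ for $\prod_{q\in J'}P_q$ is exact in $\sigma$ and gives $S_\infty$-free modules $M(\sigma)$. We need only finitely many subquotients of $\bigotimes C_q\otimes C_q$. We have
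$$M_J=M\big(\textstyle\bigotimes C_q\otimes C_q\big),\qquad M^\flat=M\big(\bigotimes C_q\otimes\mathcal O\big),\qquad M^-=M\big(\bigotimes C^0_q\otimes C_q\big).$$
The cokernel of $M^-\to M^\flat$ is $M(\bigotimes C_q/\bigotimes C_q^0)$, which is $\lambda$-torsion free. Moreover $M^\flat$ is the patched module at the parahoric level $\{0\}$ at $J'$, and $t_{J'}$ is the trace. Its pairing is constructed as above, and the formula in (P5) is the projection formula.

## 6. Special fibres

It remains to prove the second part of (P4). Fix $p\in S$ and a level away from $p$. Let $\Lambda=\mathcal O_{E'}/\lambda^j$ for a finite extension $E'/E$. All cohomology in this section has coefficients in $\mathcal V\otimes\Lambda$ or its nearby cycles $R\Psi$, and is localised at $\mathfrak m$.

### 6.1. Geometry

Let $Y_K,Y_{Kl},Y_P,Y_I$ be the geometric special fibres at hyperspecial, Klingen, paramodular and Iwahori level. Their cohomology with coefficients in $R\Psi$ is that of the generic fibre [LS]. Superscripts $\mathrm{ord}$, $1$ and $\mathrm{ss}$ denote the loci of $p$-rank two, one and zero. Let $D_K$ and $D_P$ be the non-ordinary loci.

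We use the following facts from [NO], [KO] and [Yu]; see also [vH].

- $D_K$ is smooth away from the superspecial points, where its equation is $xy=z^2$.
- The supersingular loci are proper curves. The components of $Y_K^{\mathrm{ss}}$ are rational. Each contains a superspecial point, and $p+1$ branches pass through each such point.
- The paramodular model is smooth away from finitely many superspecial points, where its equation is $xy-zw=p$.

The square of Frobenius fixes each superspecial point and acts trivially on the stalk of $\mathcal V$ there, because the centre acts trivially. Put $k=4\,(p+1)!$.

### 6.2. Restriction to the ordinary locus

**Proposition 6.1.**

1. *The map $H^3(Y_K)\to H^3(Y_K^{\mathrm{ord}})$ is injective.*
2. *The kernel of $H^3(Y_P,R\Psi)\to H^3(Y_P^{\mathrm{ord}})$ is killed by $(p^k-1)(F^k-p^k)(F+p^2u)$.*

*Proof.* Let $j:Y_K\to Y_K^{\min}$ be the minimal compactification. Its ordinary locus is affine. By Artin vanishing, the compactly supported cohomology of that locus with coefficients in $Rj_*\mathcal V$ vanishes below degree three.

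The formation of $Rj_*\mathcal V$ commutes with restriction to the Hasse divisor. Indeed, in a toroidal compactification this divisor meets only the Klingen boundary, and does so transversally, as the Hasse invariant of elliptic curves has simple zeros. Therefore $H^1(D_K)=H^1(Y_K)=0$.

Let $D^\circ$ be the smooth locus of $D_K$. Since $l$ is odd, the links of the singular points have $H^0=\Lambda$ and $H^1=0$. So $H^1(D^\circ)=0$. By excision and purity,
$$H^3_{D_K}(Y_K)=H^1(D^\circ)(-1)=0.\tag{6.1}$$
This proves (1).

It also shows that $H^1(Y_K^1)$ embeds, by residues, in $H^0(Y_K^{\mathrm{ss}}\cap D^\circ)(-1)$. Now $F^k$ fixes every branch at every superspecial point. Hence
$$F^k=p^k\quad\text{on }H^1(Y_K^1).\tag{6.2}$$

The kernel in (2) is the image of the middle term of the exact sequence
$$H^3_{Y_P^{\mathrm{ss}}}(Y_P,R\Psi)\to H^3_{D_P}(Y_P,R\Psi)\to H^3_{Y_P^1}(Y_P\setminus Y_P^{\mathrm{ss}}).\tag{6.3}$$
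The first term is dual to $H^3(Y_P^{\mathrm{ss}},R\Psi)(3)$. As $Y_P^{\mathrm{ss}}$ is a curve, this is the sum of the stalks of $R^3\Psi(3)$ at the singular points. Each stalk is the stalk of $\mathcal V(1)$ twisted by a character of order at most two. So $F^k-p^k$ kills the first term.

We turn to the third term. A point of $Y_{Kl}$ is a pair $(\mathcal A,C)$ with $C\subset\mathcal A[p]$ of order $p$. Its images under the proper maps $\pi_K$ and $\pi_P$ are $\mathcal A$ and $\mathcal A/C$. The involution $u$ takes $\mathcal A/C$ to $\mathcal A/C^\perp$.

Pass to perfections, which does not change cohomology. Over $Y_K^1$ the group $\mathcal A[p]$ is the product of its multiplicative, local–local and étale parts, and there is one choice of $C$ in each. Let $\phi_\mu,\phi_\alpha,\phi:Y_K^1\to Y_P^1$ be the three resulting maps. Comparing kernels of isogenies gives
$$\phi_\mu=\phi\circ\mathrm{Fr}^2,\qquad\phi_\alpha=u\circ\phi\circ\mathrm{Fr}.$$

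The map $\phi$ is an isomorphism onto the locus of $\mathcal B$ for which $\ker(\mathcal B^\vee\to\mathcal B)$ is not connected. Its inverse divides $\mathcal B^\vee$ by the multiplicative part of this kernel. The scheme $Y_P^1$ is the disjoint union of the images of $\phi$ and $u\phi$. So the third term of (6.3) is $H^1(Y_K^1)(-1)^{\oplus2}$, and by (6.2) it is killed by $F^k-p^{2k}$.

The map $\pi_P$ has degree $p+1$, and classifies order $p$ subgroups of $\ker(\mathcal B^\vee\to\mathcal B)$. Its local degrees along the three sections giving $\phi$, $\phi_\mu$ and $\phi_\alpha$ are $1$, $p$ and $p+1$. As maps $H^3_c(Y_K^1)\to H_c^3(Y_P^1)$, we therefore have
$$\pi_{P*}\pi_K^*=\big(1+pF^{-2}+(p+1)uF^{-1}\big)\phi_*.$$

Let $z$ lie in the image of the second map of (6.3). By (6.1), both $z$ and $uz$ are killed by $\pi_{K*}\pi_P^*$, which is adjoint to the displayed map. The adjoint of $F^{-1}$ is $p^{-3}F$. So
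$$\big(1+p^{-5}F^2+(p+1)p^{-3}uF\big)z=p^{-5}(F+p^2u)(F+p^3u)z$$
is orthogonal to the images of $\phi_*$ and $u\phi_*$, and is zero.

Finally, $F^k-p^{2k}\equiv p^{2k}(p^k-1)$ modulo $F+p^3u$. Thus $(p^k-1)(F+p^2u)z=0$, and (2) follows. ∎

### 6.3. Proof of (P4)

Let $Y^{\mathrm{mult}}\subset Y_I$ be the smooth open set where the Lagrangian subgroup is multiplicative. It is finite flat over $Y_K^{\mathrm{ord}}$ and over $Y_P^{\mathrm{ord}}$, of degrees depending only on $p$. The kernels of the two pullback maps are killed by these degrees.

On $Y^{\mathrm{mult}}$, the correspondence $U_p$ is the transpose of Frobenius, so it acts on cohomology by $p^3F^{-1}$. Restriction to $Y^{\mathrm{mult}}$ therefore intertwines $y_1$ with $\Phi=p^{3/2}F^{-1}$.

Combining this with Proposition 6.1 gives a non-zero integer $C_p$, depending only on $p$, with the following two properties for every polynomial $f$.

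1. If $h$ comes from hyperspecial level and $f(y_1)h=0$, then $C_p\,f(\Phi)h=0$.
2. If $T_0v=T_2v=pv$, $uv=\varepsilon v$ and $f(y_1)v=0$, then
$$C_p\,(\Phi^k-p^{k/2})(\Phi+\varepsilon p^{-1/2})f(\Phi)v=0.$$

For (2), note that $(p+1)^2v=(T_0+1)(T_2+1)v$ comes from paramodular level.

Let $p\in J$, and let $x:R_{J\setminus p}\to\mathcal O_{E'}$ be a point at whose generic fibre $\Phi_p$ is cyclic. Put $H_J(x)=\operatorname{Hom}_{R_J}(M_J,E')$. The dual of the fibre of $\beta_p$ at $x$ is
$$\mathbb M_\chi\otimes H_{J\setminus p}(x)\to H_J(x).\tag{6.4}$$

Reduce an integral element of $H_J(x)$ or $H_{J\setminus p}(x)$ modulo $\lambda^j$. The result factors through a finite Taylor–Wiles level. By self-duality it defines an element $v$ of the corresponding module $\Pi\otimes\Lambda$, with the same annihilator. On the cohomology classes $\Lambda^4\otimes v$, the operator $\Phi$ acts by a conjugate of $x(\Phi_p)$.

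Apply (1) and (2) to these classes and let $j\to\infty$. We find that the $\mathcal H_p$-span of any non-zero $h\in H_{J\setminus p}(x)$ satisfies both hypotheses of Lemma 3.1. So (6.4) is injective on $\mathbb M_\chi\otimes h$ for every such $h$, and this remains true after enlarging $E'$.

The socle of $\mathbb M_\chi$ is absolutely simple. A non-zero kernel of (6.4) would therefore meet some $\mathbb M_\chi\otimes h$. Hence (6.4) is injective, and $\beta_p$ is surjective at $x$. Since $R_{J\setminus p}[1/l]$ is Jacobson, this proves (P4), and completes the proofs of Theorems A and B. ∎
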